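# Translative coverings and packings of convex bodies that beat every lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 3$ we construct a centrally symmetric convex polytope in $\mathbb R^d$ that has a covering by translates thinner than all its lattice coverings. For every $d\ge4$ we construct a centrally symmetric convex body that has a packing by translates denser than all its lattice packings. In both cases the translation vectors form two cosets of a lattice. The proofs use no computer calculations.

## 1. Introduction

For a convex body $K\subset\mathbb R^d$, let $\vartheta_T(K)\le\vartheta_L(K)$ be its translative and lattice covering densities. Let $\delta_T(K)\ge\delta_L(K)$ be its translative and lattice packing densities. It is a classical question whether either inequality can be strict; see [3, 4, 14].

The known results for convex bodies all give equality.

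- In the plane, $\delta_T=\delta_L$ always holds (Rogers [12]), and $\vartheta_T=\vartheta_L$ holds for centrally symmetric bodies (L. Fejes Tóth [6]; see also Bambah and Rogers [2]).
- Januszewski [9] proved $\vartheta_T=\vartheta_L$ for triangles. Sriamorn and Xue [13] extended this to quarter-convex disks, which include all convex quadrilaterals.
- In every dimension, a convex body that tiles by translations also tiles by a lattice (Venkov; McMullen [11]).
- For balls, $\delta_T=\delta_L$ in dimensions $3$, $8$ and $24$ [8, 15, 5].

Counterexamples are known for non-convex sets, such as Stein's star body [14] and the polygon of Bezdek and Kertész (see [3]). To my knowledge, no convex body in any dimension was known to satisfy $\vartheta_T<\vartheta_L$ or $\delta_T>\delta_L$. We construct both kinds.

**Theorem A.** *For every $d\ge3$ there is a centrally symmetric convex polytope $K\subset\mathbb R^d$ with $\vartheta_T(K)<\vartheta_L(K)$.*

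Thus Fejes Tóth's equality holds for all centrally symmetric convex bodies in $\mathbb R^d$ if and only if $d\le2$.

**Theorem B.** *For every $d\ge4$ there is a centrally symmetric convex body $K\subset\mathbb R^d$ with $\delta_T(K)>\delta_L(K)$.*

In both theorems a union of two cosets of a lattice beats every lattice. The examples can also be made smooth and strictly convex (Section 6). We do not settle the two remaining cases, which are coverings by non-symmetric planar bodies and packings in dimension three.

Our bodies are perturbations of size $\varepsilon$ of space-filling polytopes. A competitive lattice must then be close to a tiling lattice. To first order in $\varepsilon$, the optimization over all lattices reduces to a few linear inequalities. We choose the perturbation so that these cannot be satisfied, while an arrangement of two cosets remains possible.

## 2. Voronoi cells

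Let $\Lambda$ be a lattice in a Euclidean space, with Voronoi cell
$$P=\{p:\langle v,p\rangle\le |v|^2/2\ \text{ for all }v\in\Lambda\}.$$
A vector $v$ whose inequality defines a facet $F_v$ is a *facet vector*. Two facet vectors are *adjacent* if their facets meet in a ridge, that is, a face of codimension two. We use the following standard facts.

- A nonzero $v\in\Lambda$ is a facet vector exactly when $0$ and $v$ are the only lattice points nearest to $v/2$. The facet $F_v$ is symmetric about $v/2$. The facet vectors generate $\Lambda$.
- Two-dimensional Delaunay cells are acute triangles or rectangles. Hence adjacent $v,v'$ satisfy $\langle v,v'\rangle\ge0$. If this inequality is strict, then $v-v'$ is a facet vector, and the only tiles meeting the relative interior of $F_v\cap F_{v'}$ are $P$, $P+v$ and $P+v'$.

The divergence theorem on $P$ gives numbers $\omega_v>0$, indexed by the facet vectors, such that every linear map $E$ satisfies
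$$\operatorname{tr}E=\sum_v\omega_v\langle v,Ev\rangle. \tag{1}$$

Call a facet vector *firm* if it is orthogonal to no adjacent facet vector. Call $\Lambda$ *rigid* if its firm vectors generate it.

**Lemma 1.** *If $\Lambda$ is rigid and $P+Y$ is a tiling, then $Y$ is a coset of $\Lambda$.*

*Proof.* It suffices to show that if $0\in Y$ and $v$ is firm, then $v\in Y$. A generic point of $F_v$ lies in the relative interior of the facet $F'=F_{-v}+y=F_v+y-v$ of another tile $P+y$.

Suppose $y\ne v$. Then the relative interior of $F'$ contains a relatively open piece of a ridge $R\subset F_v$. Choose a point in this piece such that every facet hyperplane of a tile through the point contains $R$. Near this point, every tile containing it is a half-space or a wedge with edge $\operatorname{aff}R$.

The tile $P+y$ occupies the angle $\pi$. Since $v$ is firm, $P$ occupies an angle in $(\pi/2,\pi)$. The remaining angle lies in $(0,\pi/2)$. It cannot be filled, because all dihedral angles of $P$ are at least $\pi/2$. ∎

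Put $N(s)=(s+\Lambda)\cap\operatorname{int}(2P)$.

**Lemma 2.** *The origin is a convex combination of the points of $N(s)$ with all coefficients positive. If $\Lambda$ is rigid and $s\notin\Lambda$, then $0\in\operatorname{int}\operatorname{conv}N(s)$.*

*Proof.* Up to null sets, the pieces $P\cap(P+p)$, $p\in N(s)$, partition $P$. So do their translates $(P-p)\cap P$. Comparing centroids gives
$$\sum_{p\in N(s)}\operatorname{vol}(P\cap(P+p))\,p=0.$$

For the second claim it remains to show that $N(s)$ spans the space. Suppose a nonzero linear functional $\ell$ vanishes on it. Then tiles $P+v$ with $v\in\Lambda$ and $P+p$ with $p\in s+\Lambda$ overlap only if $\ell(v)=\ell(p)$. Hence
$$Y=\{v\in\Lambda:\ell(v)\ne0\}\cup\{p\in s+\Lambda:\ell(p)=0\}$$
gives a tiling. It meets two different cosets of $\Lambda$, contrary to Lemma 1. ∎

Write $E^{\rm s}$ for the self-adjoint part of $E$.

**Lemma 3.** *Suppose no nonzero quadratic form vanishes on all facet vectors. There are $c_0,C_0>0$ such that, if $\eta\ge0$ and $\langle v,Ev\rangle\le\eta$ for all facet vectors $v$, then*
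$$c_0\|E^{\rm s}\|\le C_0\eta-\operatorname{tr}E.$$

*Proof.* The sum $\sum\omega_v|\langle v,Ev\rangle|$ is a norm of $E^{\rm s}$. By (1) it is at most $2\eta\sum\omega_v-\operatorname{tr}E$. ∎

**Lemma 4.** *Let $\ell_1,\dots,\ell_m$ be linear functionals with sum zero that span a space of dimension $m-1$. If $\sum b_i<0$, there is a point $p$ with $\ell_i(p)>b_i$ for all $i$ and $|p|=O(\max|b_i|)$.*

*Proof.* Solve $\ell_i(p)=b_i-\frac1m\sum_j b_j$. ∎

The next lemma reduces lattice coverings to a first-order problem. Throughout the paper, limits are taken along sequences $\varepsilon\downarrow0$, and we pass to subsequences freely.

**Lemma 5.** *Let $\Lambda$ be rigid. Let $M_\varepsilon$ be convex bodies on which $\langle v,p\rangle\le|v|^2/2+C\varepsilon$ for every facet vector $v$. Suppose $M_\varepsilon+L_\varepsilon$ are lattice coverings with $\det L_\varepsilon\ge\det\Lambda$. Then, along a subsequence,*
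$$L_\varepsilon=(I+\varepsilon E_\varepsilon)\Lambda,\qquad E_\varepsilon\to E,\qquad \operatorname{tr}E\ge0,$$
*and $\langle v,Ev\rangle\le2C$ for all facet vectors $v$. Moreover, each point $m$ has a fixed neighbourhood that, for small $\varepsilon$, is covered by the sets $M_\varepsilon+v+\varepsilon E_\varepsilon v$ with $v\in\Lambda$ and $m\in P+v$.*

*Proof.* The covering radii of the $L_\varepsilon$ are bounded, so their successive minima are bounded above. Their determinants are bounded below, so their first minima are bounded below. By Mahler's compactness theorem we may assume that $L_\varepsilon$ converges.

The limit lattice gives a covering by $P$ of density at most one, hence a tiling. By Lemma 1 it is $\Lambda$. Thus $L_\varepsilon=(I+A)\Lambda$ with $A=A_\varepsilon\to0$. The assertion about neighbourhoods follows, since $M_\varepsilon\subset(1+O(\varepsilon))P$.

For a facet vector $v$, the point $(I+A)v/2$ is therefore covered by $M_\varepsilon$ or by $M_\varepsilon+(I+A)v$. Either way,
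$$\langle v,Av\rangle\le2C\varepsilon.$$
Also $\operatorname{tr}A\ge-O(\|A\|^2)$, because $\det(I+A)\ge1$. Put $\eta=\varepsilon+\|A\|^2$. Then (1) gives $\langle v,Av\rangle=O(\eta)$ for all facet vectors.

Let $v$ be firm and $v'$ adjacent to it. Take $m$ in the relative interior of their common ridge, and write points as $m+p$. The three translates covering a neighbourhood of $m$ lie in the half-spaces
$$\langle v,p\rangle\le C\varepsilon,\qquad \langle v'-v,p-Av\rangle\le C\varepsilon,\qquad \langle -v',p-Av'\rangle\le C\varepsilon .$$
By Lemma 4,
$$\langle v'-v,Av\rangle-\langle v',Av'\rangle+3C\varepsilon\ge0.$$
So $\langle v',Av\rangle\ge-O(\eta)$, and likewise $\langle v,Av'\rangle\ge-O(\eta)$. Since $\langle v-v',A(v-v')\rangle=O(\eta)$, both quantities are $O(\eta)$.

The vector $v$ and its adjacent vectors span the space, so $Av=O(\eta)$. The firm vectors also span, so $\|A\|=O(\varepsilon+\|A\|^2)$. Hence $A=O(\varepsilon)$. Take a convergent subsequence of $E_\varepsilon=A/\varepsilon$. ∎

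## 3. Theorem A in dimension three

### 3.1 The polytope

Give $\mathbb R^3$ the Euclidean norm with square $x^2+y^2+z^2/4$. Let $\Lambda$ be generated by
$$a=(2,0,0),\qquad b=(0,2,0),\qquad e=(1,1,4).$$
The Voronoi inequalities of $\pm a$, $\pm b$ and $(\pm1,\pm1,\pm4)$ define the elongated dodecahedron
$$P=\{|x|\le1,\ |y|\le1,\ |x|+|y|+|z|\le3\}.$$
In these coordinates $\operatorname{vol}P=16=\det\Lambda$, so $P$ is the Voronoi cell. The vectors $(\pm1,\pm1,\pm4)$ generate $\Lambda$ and are orthogonal to no facet vector. Thus $\Lambda$ is rigid. It also satisfies the hypothesis of Lemma 3.

The eighteen vertices of $P$ are
$$(\pm1,\pm1,\pm1),\qquad(0,0,\pm3),\qquad(\pm1,0,\pm2),\qquad(0,\pm1,\pm2).$$
The tiles $P+v$ containing $m_\Pi=(1,1,1)$ and $m_T=(1,0,2)$ are indexed, respectively, by
$$\Pi=\{0,a,b,a+b,e\},\qquad T=\{0,a,e,e-b\}.$$
The points $\pm(m_\Pi-v)$, $v\in\Pi$, and $\pm(m_T-v)$, $v\in T$, list every vertex of $P$ exactly once.

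Let $\chi(ia+jb+ke)\in\{0,1\}$ be the parity of $i+j$. Call lattice points *even* or *odd* accordingly, and let $\Gamma$ be the even sublattice. Put
$$w=(4,5,0),\qquad x_v=v+\varepsilon\chi(v)w,\qquad X_\varepsilon=\{x_v:v\in\Lambda\}.$$
Thus $X_\varepsilon=\Gamma\cup(\Gamma+a+\varepsilon w)$ has the same number of points per unit volume as $\Lambda$.

Consider the following table.

| Row | $\Delta$ | $\sigma$ | $m$ | $q$ |
|---|---|---|---|---|
| 1 | $0,\ a,\ a+b,\ e$ | $+1$ | $m_\Pi$ | $(0,0,0)$ |
| 2 | $0,\ b,\ a+b,\ e$ | $+1$ | $m_\Pi$ | $(-4,4,0)$ |
| 3 | $0,\ a,\ b,\ e$ | $-1$ | $m_\Pi$ | $(0,-6,6)$ |
| 4 | $a,\ b,\ a+b,\ e$ | $-1$ | $m_\Pi$ | $(12,0,12)$ |
| 5 | $0,\ a,\ e,\ e-b$ | $+1$ | $m_T$ | $\frac14(8,10,-35)$ |
| 6 | $0,\ a,\ e,\ e-b$ | $-1$ | $m_T$ | $-\frac14(8,10,-35)$ |
| 7 | $0,\ a,\ b,\ a+b$ | $+1$ | $(1,1,0)$ | $(0,0,0)$ |

Define $K_\varepsilon$ as the convex hull of the points
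$$\pm\bigl(m-v+\varepsilon(q-\sigma\chi(v)w)\bigr), \tag{2}$$
taken over all rows and all $v\in\Delta$. It is a centrally symmetric polytope within Hausdorff distance $O(\varepsilon)$ of $P$.

The pyramid $\Pi$ can be cut into two tetrahedra along either diagonal of its base. The set $X_\varepsilon$ will use the two cuts alternately. In a lattice, all translates of the pyramid must have the same shape, and we will see that this forces a loss of volume.

### 3.2 The non-lattice covering

**Proposition 6.** $K_\varepsilon+X_\varepsilon=\mathbb R^3$.

*Proof.* We first build a triangulation. Each slab $4k\le z\le4k+4$ is tiled face to face by lattice translates of the pyramids $\pm\operatorname{conv}\Pi$ and the tetrahedra $\pm\operatorname{conv}T$. Cut each upward pyramid along the even diagonal of its square base. Cut each downward pyramid along the odd diagonal. This triangulates every slab.

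Now raise all even vertices by a small fixed amount. On each slab this induces a piecewise linear map that preserves vertical lines and is strictly increasing on them. Over each square, the gap between two consecutive deformed slabs is the tetrahedron spanned by the four corners. Inserting these tetrahedra gives a triangulation $\mathcal T$ of $\mathbb R^3$ with vertices labelled by $\Lambda$.

Up to translations by $\Gamma$ and the reflection $v\mapsto a-v$, the label sets of the tetrahedra of $\mathcal T$ are the sets $\Delta$ in rows with $\sigma=+1$ and the sets $a+\Delta$ in rows with $\sigma=-1$.

We claim that for each tetrahedron the four sets $K_\varepsilon+x_v$ have a common point. For $\sigma=+1$, formula (2) shows that $m+\varepsilon q$ is such a point. For $\sigma=-1$, we have $x_{a+v}=x_a+v-\varepsilon\chi(v)w$, so $x_a+m+\varepsilon q$ is such a point. The remaining tetrahedra follow from $\Gamma$-periodicity, $x_{a-v}=x_a-x_v$ and $K_\varepsilon=-K_\varepsilon$.

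We finish with a standard topological argument; compare Balitskiy [1, Lemma 5.3] and Lian and Xue [10]. Send the barycentre of each simplex of $\mathcal T$ to a common point of the sets $K_\varepsilon+x_v$ indexed by its vertices. Extend affinely on the barycentric subdivision to a map $\Phi$.

Each maximal simplex of the subdivision contains one original vertex $v$, and by convexity $\Phi$ maps it into $K_\varepsilon+x_v$. The map $\Phi$ is continuous and $\Phi-\mathrm{id}$ is bounded. By Brouwer's theorem, $\Phi$ is onto. ∎

### 3.3 Every lattice does worse

**Proposition 7.** *Let $E_\varepsilon\to E$ be linear maps of $\mathbb R^3$. Suppose the sets $K_\varepsilon+v+\varepsilon E_\varepsilon v$ with $v\in\Pi$ cover a fixed neighbourhood of $m_\Pi$, and those with $v\in T$ cover a fixed neighbourhood of $m_T$. Then $\operatorname{tr}E\le-1/16$.*

*Proof.* **Step 1: magnification.** Fix $m=m_\Pi$ or $m=m_T$, and let $v$ range over $\Pi$ or $T$ accordingly. Let $S_v$ be the set of vectors $q-\sigma\chi(v)w$ from the rows with this $m$ and with $v\in\Delta$. Put
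$$C_v=\operatorname{conv}S_v+(\text{tangent cone of $P$ at }m-v).$$
We claim that the sets $C_v+Ev$ cover $\mathbb R^3$.

Write the points (2) as $p_i+\varepsilon q_i$ with $p_i\in P$. Given $p$, there is a $v$ such that, along a subsequence, we have convex combinations
$$m-v+\varepsilon(p-E_\varepsilon v)=\sum_i t_i(p_i+\varepsilon q_i).$$
Apply a functional exposing the vertex $m-v$ of $P$. This shows that the terms with $p_i\ne m-v$ have total weight $O(\varepsilon)$. The other terms have $q_i\in S_v$. Hence
$$p-E_\varepsilon v=\sum_i t_iq_i+\varepsilon^{-1}\sum_i t_i\bigl(p_i-(m-v)\bigr)$$
is within $O(\varepsilon)$ of the closed set $C_v$. This proves the claim.

Write $\alpha=Ea$, $\beta=Eb$ and $\gamma=Ee$, and put $\zeta=2\gamma_3-\alpha_3-\beta_3$. Since $2e-a-b=(0,0,8)$,
$$8\operatorname{tr}E=\zeta+4\alpha_1+4\beta_2. \tag{3}$$

**Step 2: the point $m_\Pi$.** Here the data are as follows. The last column follows from the two before it.

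| $v$ | $S_v$ | Tangent cone | Valid on $C_v$ |
|---|---|---|---|
| $0$ | $(0,0,0)$, $(-4,4,0)$, $(0,-6,6)$ | $x\le0$, $y\le0$, $x+y+z\le0$ | $x\le0$, $x+y+z\le0$ |
| $a$ | $(-4,-5,0)$, $(4,-1,6)$, $(16,5,12)$ | $x\ge0$, $y\le0$, $-x+y+z\le0$ | $2y-x\le-6$ |
| $b$ | $(-8,-1,0)$, $(4,-1,6)$, $(16,5,12)$ | $x\le0$, $y\ge0$, $x-y+z\le0$ | $y\ge-1$ |
| $a+b$ | $(0,0,0)$, $(-4,4,0)$, $(12,0,12)$ | $x\ge0$, $y\ge0$, $-x-y+z\le0$ | $y\ge0$, $-x-y+z\le0$ |
| $e$ | $(0,0,0)$, $(-4,4,0)$, $(0,-6,6)$, $(12,0,12)$ | $z\ge\lvert x\rvert+\lvert y\rvert$ | $x+y+z\ge0$, $-x-y+z\ge0$ |

Every ray with direction $(-1,-1,2)$ eventually leaves the three sets indexed by $a$, $b$ and $a+b$, because this direction lies in none of their cones. The function $x+y+z$ is constant on such a ray. So it takes every real value on $C_0\cup(C_e+\gamma)$, which forces
$$\gamma_1+\gamma_2+\gamma_3\le0.$$
Similarly, rays with direction $(1,1,2)$ leave the sets indexed by $0$, $a$ and $b$. Hence $-x-y+z$ is nonpositive at $\gamma-\alpha-\beta$. Adding the two inequalities gives
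$$\zeta+\alpha_1+\alpha_2+\beta_1+\beta_2\le0. \tag{4}$$

Next put $y_0=\beta_2+\min(\alpha_2,-1)$. For $\eta>0$ and very negative $z$, the point $(\eta,y_0-\eta,z)$ lies in none of the sets indexed by $0$, $b$, $a+b$ and $e$. It therefore lies in $C_a+\alpha$. Letting $\eta\to0$ gives $2(y_0-\alpha_2)+\alpha_1\le-6$. Thus at least one of the following holds:
$$\alpha_1+2\beta_2\le-6, \tag{5a}$$
$$\alpha_1-2\alpha_2+2\beta_2\le-4. \tag{5b}$$

**Step 3: the point $m_T$.** Let $\lambda,\lambda'>1$ and $|\mu|,|\mu'|\le1$. In each row below, the functional $\ell_v$ is nonpositive on the tangent cone.

| $v$ | $S_v$ | Tangent cone | $\ell_v$ |
|---|---|---|---|
| $0$ | $\pm\frac14(8,10,-35)$ | $x\le0$, $x+\lvert y\rvert+z\le0$ | $\lambda x+\mu y+z$ |
| $a$ | $\pm\frac14(8,10,35)$ | $x\ge0$, $-x+\lvert y\rvert+z\le0$ | $-\lambda x-\mu y+z$ |
| $e$ | $\pm\frac14(8,10,-35)$ | $y\ge0$, $\lvert x\rvert-y-z\le0$ | $-\mu'x-\lambda'y-z$ |
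| $e-b$ | $\pm\frac14(8,10,35)$ | $y\le0$, $\lvert x\rvert+y-z\le0$ | $\mu'x+\lambda'y-z$ |

The four functionals have sum zero and rank three. By Step 1 and Lemma 4,
$$\sum_{v\in T}\Bigl(\ell_v(Ev)+\max_{S_v}\ell_v\Bigr)\ge0.$$
Written out, this says
$$\zeta+\lambda\alpha_1+\mu\alpha_2+\mu'\beta_1+\lambda'\beta_2\le\tfrac12|8\lambda+10\mu-35|+\tfrac12|8\mu'+10\lambda'-35|.$$
The choices $(\lambda,\mu,\mu',\lambda')=(6,-1,-1,5)$ and $(\frac{15}4,\frac12,0,\frac72)$ give
$$\zeta+6\alpha_1-\alpha_2-\beta_1+5\beta_2\le5, \tag{6a}$$
$$\zeta+\tfrac{15}4\alpha_1+\tfrac12\alpha_2+\tfrac72\beta_2\le0. \tag{6b}$$

**Step 4: conclusion.** If (5a) holds, add it to (4) and (6a) to get
$$2\zeta+8\alpha_1+8\beta_2\le-1.$$
If (5b) holds, add one quarter of it to (6b) to get
$$\zeta+4\alpha_1+4\beta_2\le-1.$$
In both cases (3) gives $\operatorname{tr}E\le-1/16$. ∎

*Proof of Theorem A for $d=3$.* Proposition 6 gives $\vartheta_T(K_\varepsilon)\le\operatorname{vol}K_\varepsilon/16$. Suppose that $K_\varepsilon$ had a covering lattice of determinant at least $16$ for arbitrarily small $\varepsilon$. Lemma 5 would produce a map $E$ with $\operatorname{tr}E\ge0$ satisfying the hypotheses of Proposition 7, a contradiction.

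The optimal lattice covering density is attained. Hence $\vartheta_L(K_\varepsilon)>\operatorname{vol}K_\varepsilon/16$ for all sufficiently small $\varepsilon>0$. ∎

## 4. Theorem A in higher dimensions

We stack copies of the three-dimensional example in widely separated layers.

Keep the notation of Section 3. Let $d=3+k$, and write $\mathbb R^d$ as the orthogonal sum of our three-dimensional space $V$ and a space with orthonormal basis $f_1,\dots,f_k$. Let $\pi$ be the projection onto $V$, and let $R=\max_{p\in P}|p|$. For $H>R$ and $s_1,\dots,s_k\in V$, put
$$L'=\sum_j\mathbb Z(s_j+Hf_j),\qquad L=\Lambda+L'.$$
Let $Q$ be the Voronoi cell of $L$. The constants $C,C',C''$ and the implied constants in this section do not depend on $H$ or the $s_j$.

We need three properties of $L$.

1. The points of $L$ nearest to any point of $V$ lie in $\Lambda$, because $H>R$. In particular, the facet vectors of $L$ in $V$ are those of $\Lambda$. Also $\pi Q\subset P$, so $\pi u\in2P$ for every facet vector $u$ of $L$.

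2. For $p\in N(s_j)$, the vector $u=p+Hf_j$ is a facet vector. Indeed, within their own layers, $0$ and $u$ are the unique points nearest to $u/2$. Their squared distance from $u/2$ is at most $R^2+H^2/4$. Every other layer is at squared distance at least $5H^2/4$.

3. For each $H$, the $s_j$ can be chosen so that $L$ is rigid. Fix the integer coordinates of $u\in L\setminus\Lambda$ and $u'\in L\setminus\{0\}$. Then $\langle u,u'\rangle$ is a nonconstant polynomial in $(s_1,\dots,s_k)$. Choose the $s_j$ outside these countably many zero sets. All facet vectors outside $V$ are then firm, and so are the vectors $(\pm1,\pm1,\pm4)$. Together they generate $L$.

Make this choice. For a constant $C$, define the centrally symmetric polytope
$$M_\varepsilon=\{p:\ \pi p\in K_\varepsilon,\ \ \langle u,p\rangle\le|u|^2/2+C\varepsilon\text{ for all facet vectors $u$ of }L\}.$$

**The covering.** We show that $M_\varepsilon+(X_\varepsilon+L')=\mathbb R^d$ if $C$ is large enough. Given $p$, translate it by an element of $L'$ so that a nearest point of $L$ lies in $\Lambda$. By Proposition 6, $\pi p-x_v\in K_\varepsilon$ for some $v\in\Lambda$.

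Then $\pi p-v$ is within $O(\varepsilon)$ of $P$, so $|\pi p-v|\le\operatorname{dist}(\pi p,\Lambda)+O(\varepsilon)$. Squaring and adding $|p-\pi p|^2$ gives, for every $u\in L$,
$$|p-v|^2\le\operatorname{dist}(p,L)^2+O(\varepsilon)\le|p-v-u|^2+O(\varepsilon).$$
Thus $\langle u,p-v\rangle\le|u|^2/2+O(\varepsilon)$. For facet vectors, $|\langle u,w\rangle|\le2R|w|$ by property 1. Hence $p-x_v\in M_\varepsilon$ for a suitable $C$, which we now fix.

The set $X_\varepsilon+L'$ consists of two cosets of $\Gamma+L'$. The covering has density $\operatorname{vol}M_\varepsilon/\det L$.

**Lattices.** Suppose $M_\varepsilon$ has a covering lattice of determinant at least $\det L$ for arbitrarily small $\varepsilon$. Apply Lemma 5 to $L$ to obtain $E$ with $\operatorname{tr}E\ge0$. Put $E_0=\pi E|_V$.

By property 1, projecting the local coverings at $m_\Pi$ and $m_T$ onto $V$ gives the hypotheses of Proposition 7 for $E_0$. Hence
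$$\kappa:=-\operatorname{tr}E_0\ge1/16.$$
We also have $\langle v,E_0v\rangle\le2C$ for the facet vectors of $\Lambda$. So Lemma 3 gives $\|E_0^{\rm s}\|\le C'\kappa$.

By Lemma 2, choose convex weights $t_p$ on $N(s_j)$ with $\sum t_pp=0$. Average the inequalities $\langle u,Eu\rangle\le2C$ over $u=p+Hf_j$ with these weights. The mixed terms cancel, leaving
$$H^2\langle f_j,Ef_j\rangle\le2C-\sum_pt_p\langle p,E_0p\rangle\le C''\kappa.$$
Therefore $\operatorname{tr}E\le-\kappa(1-kC''/H^2)$. This is negative if $H$ was chosen large enough, a contradiction.

So $\vartheta_T(M_\varepsilon)<\vartheta_L(M_\varepsilon)$ for all sufficiently small $\varepsilon>0$. ∎

## 5. Proof of Theorem B

### 5.1 The body

We start with fresh notation. Let $n=d-1\ge3$, give $\mathbb R^n$ its standard inner product, and put
$$\Lambda=2\mathbb Z^n\cup\bigl(2\mathbb Z^n+(1,\dots,1)\bigr).$$
Its Voronoi cell is
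$$P=\{x:\|x\|_\infty\le1,\ \|x\|_1\le n/2\}.$$
Since $n\ge3$, the facet vectors are the $\pm2e_i$ and all $h\in\{\pm1\}^n$. The hypothesis of Lemma 3 holds.

On $F_h\cap F_{h'}$ we have $x_j=0$ whenever $h_j\ne h'_j$. So adjacent $h,h'$ differ in exactly one coordinate, and $\langle h,h'\rangle=n-2>0$. Also $\langle h,2e_i\rangle\neq0$. Thus every $h$ is firm, and $\Lambda$ is rigid.

Choose numbers $c_h\in[-\frac12,\frac12]$ with
$$c_h\equiv\tfrac14(h_1+\dots+h_{n-1})\pmod1,\qquad c_{-h}=-c_h.$$
Define
$$g_{\pm2e_i}(t)=\tfrac14-t^2,\qquad g_h(t)=\tfrac18-(t-c_h)^2,$$
and
$$D_\varepsilon=\{(x,t):\ |t|\le1,\ \ \langle v,x\rangle\le|v|^2+\varepsilon g_v(t)\text{ for all facet vectors }v\}.$$
The $g_v$ are concave and $g_{-v}(-t)=g_v(t)$. So $D_\varepsilon$ is a centrally symmetric convex body, and it tends to $2P\times[-1,1]$.

Our body is $K=\frac12D_\varepsilon$. Its translates by a set $X$ form a packing exactly when no nonzero difference of points of $X$ lies in $\operatorname{int}D_\varepsilon$.

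The good packings consist of columns over the points of $\Lambda$. The functions $g_{\pm2e_i}$ fix the relative heights of the columns within each coset of $2\mathbb Z^n$. A lattice then has only two choices for the height of one coset relative to the other. The functions $g_h$ favour a third choice.

### 5.2 The non-lattice packing

Let $\chi=0$ on $2\mathbb Z^n$ and $\chi=1$ on the other coset. Let $A$ be the antisymmetric matrix with $A_{ij}=2^{i+j}$ for $i<j$. Put
$$X_\varepsilon=\Bigl\{\bigl((I+\varepsilon A)v-\tfrac\varepsilon8\chi(v)e_n,\ t\bigr):\ v\in\Lambda,\ \ t\equiv\tfrac14\bigl(\textstyle\sum_iv_i+\chi(v)\bigr)\ (\mathrm{mod}\ 1)\Bigr\}.$$
This is the union of a lattice and one of its cosets. Its volume per point is
$$\det(I+\varepsilon A)\det\Lambda=(1+O(\varepsilon^2))\det\Lambda. \tag{7}$$

**Proposition 8.** *For small $\varepsilon$, $K+X_\varepsilon$ is a packing.*

*Proof.* Up to sign, every difference of points of $X_\varepsilon$ is itself a point $(x,t)\in X_\varepsilon$. Let it be nonzero, with label $v$. We show that it is not in $\operatorname{int}D_\varepsilon$. This holds for all $v\notin2P$ once $\varepsilon$ is small. Four cases remain.

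- If $v=0$, then $|t|\ge1$.
- If $v=\pm2e_i$, then $t\equiv\frac12\pmod 1$. Thus $g_v(t)\le0$, while $\langle v,x\rangle=|v|^2$.
- If $v=h$, then $t-c_h\equiv(h_n+1)/4\pmod 1$. Thus $g_h(t)\le-h_n/8$, while $\langle h,x\rangle=|h|^2-\varepsilon h_n/8$.
- Otherwise $v\in\{0,\pm2\}^n$ has at least two nonzero coordinates. For each of them, $v_i(Av)_i$ is a nonempty signed sum of distinct powers of two, hence a nonzero integer. These integers have sum $\langle v,Av\rangle=0$, so one of them is at least $1$. For the corresponding facet vector $u=v_ie_i$, we get $\langle u,x\rangle\ge|u|^2+\varepsilon>|u|^2+\varepsilon g_u(t)$. ∎

### 5.3 Every lattice does worse

By (7) and Proposition 8, the next statement proves Theorem B.

**Proposition 9.** *There is $c>0$ such that, for small $\varepsilon$, every packing lattice of $K$ has determinant at least $(1+c\varepsilon)\det\Lambda$.*

We first record an estimate.

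**Lemma 10.** *Let matrices $B\to0$ and numbers $r\ge0$, $r\to0$, satisfy*
$$(1+r)\det(I+B)\le1+o(\varepsilon),\qquad \langle v,Bv\rangle\ge-O(\varepsilon)-o(r)$$
*for all facet vectors $v$. Then $r=O(\varepsilon)$ and $\operatorname{tr}B\le o(\varepsilon)$.*

*Proof.* Put $S=B^{\rm s}$. Adding an antisymmetric matrix to a positive definite matrix does not decrease the determinant. So $\det(I+B)\ge\det(I+S)$, and
$$r+\operatorname{tr}B\le o(\varepsilon)+o(r+\|S\|).$$
Lemma 3, applied to $-B$, gives $c_0\|S\|\le\operatorname{tr}B+O(\varepsilon)+o(r)$. Together these yield $r+\|S\|=O(\varepsilon)$. The displayed inequality then gives $\operatorname{tr}B\le o(\varepsilon)$. ∎

*Proof of Proposition 9.* Otherwise there are packing lattices $L_\varepsilon$ with
$$\det L_\varepsilon\le(1+o(\varepsilon))\det\Lambda.$$
By Mahler's theorem we may assume $L_\varepsilon=T_\varepsilon L$, where $T_\varepsilon\to I$. The lattice $L$ packs $P\times[0,1]$ with density at least one, so it gives a tiling.

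**The possible limits.** A generic horizontal section of this tiling is a tiling by $P$. By Lemma 1, for generic $t\in(0,1)$ the points of $L$ with height in $(t-1,t)$ project bijectively onto $\Lambda$. In particular, all points with height in $(-1,1)$ project into $\Lambda$.

Suppose $L$ has a point $(v,t_0)$ with $0<t_0<1$. For generic $t<t_0$ close to $t_0$, there is another point over $v$ with height in $(t-1,t)$. Their difference is vertical, and its length is less than $1+t_0-t$. By the packing condition its length is at least $1$. Letting $t\uparrow t_0$ shows that $(0,1)\in L$.

If there is no such point, then the points of $L$ of height zero form $\Lambda\times\{0\}$. Comparing determinants gives $L=(\Lambda\times\{0\})+\mathbb Z(s,1)$ for some $s$. If $s\in\Lambda$, then again $(0,1)\in L$. This leaves two cases.

**Case 1: $L=(\Lambda\times\{0\})+\mathbb Z(s,1)$ with $s\notin\Lambda$.**

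The horizontal part of $T_\varepsilon(v,0)$ is $(I+B)v$, where $B\to0$. The images of the layers of heights $0$ and $1$ lie in parallel hyperplanes $t=\ell(x)$ and $t=\rho+\ell(x)$, with $\ell\to0$ and $\rho\to1$. We have
$$\det L_\varepsilon=\rho\det(I+B)\det\Lambda.$$

For $p\in N(s)$, the point $T_\varepsilon(p,1)$ strictly satisfies all the inequalities involving the $g_v$. So its height is at least $1$. By Lemma 2, the horizontal parts of these points have $0$ in their convex hull when $\varepsilon$ is small. Hence $\rho\ge1$.

For a facet vector $v$, the point $T_\varepsilon(v,0)$ strictly satisfies every defining inequality of $D_\varepsilon$ other than the one indexed by $v$. Since it is not interior to $D_\varepsilon$,
$$\langle v,Bv\rangle\ge\varepsilon g_v(0)-o(\varepsilon).$$
Lemma 10, with $r=\rho-1$, gives $\operatorname{tr}B\le o(\varepsilon)$. But the inequalities for $v=2e_i$ give $\operatorname{tr}B\ge n\varepsilon/16-o(\varepsilon)$, a contradiction.

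**Case 2: $(0,1)\in L$.**

Here $L$ projects onto $\Lambda$. Write $T_\varepsilon(0,1)=\rho(\tau,1)$, where $\tau\to0$ and $\rho\to1$. The packing condition gives $r:=\rho-1\ge0$. There are a matrix $B\to0$ and a homomorphism $\theta:\Lambda\to\mathbb R/\rho\mathbb Z$ such that
$$L_\varepsilon=\{((I+B)v+t\tau,\ t):\ v\in\Lambda,\ t\equiv\theta(v)\ (\mathrm{mod}\ \rho)\}.$$
Again $\det L_\varepsilon=\rho\det(I+B)\det\Lambda$. As in Case 1, each facet vector $v$ satisfies
$$\langle v,Bv\rangle+t\langle v,\tau\rangle\ge\varepsilon g_v(t)\qquad\text{whenever }t\equiv\theta(v),\ |t|<1. \tag{8}$$

Let $t_v\in[0,\rho)$ represent $\theta(v)$. We may assume $t_v\to t_v^*\in[0,1]$. If both $t_v$ and $t_v-\rho$ lie in $(-1,1)$, take the convex combination of their inequalities (8) that eliminates $\tau$. Otherwise one of these two numbers has absolute value at most $r$, and we use its inequality alone. In either situation,
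$$\langle v,Bv\rangle\ge\varepsilon\bigl[(1-t_v^*)g_v(t_v^*)+t_v^*g_v(t_v^*-1)\bigr]-o(\varepsilon)-o(r). \tag{9}$$
(If the second situation occurs infinitely often, then $t_v^*\in\{0,1\}$ and the bracket equals $g_v(0)$.)

Lemma 10 now gives $r=O(\varepsilon)$ and
$$\operatorname{tr}B\le o(\varepsilon). \tag{10}$$
For $v=2e_i$, inequality (9) becomes
$$4B_{ii}\ge\varepsilon\bigl(t^*_{2e_i}-\tfrac12\bigr)^2-o(\varepsilon).$$
With (10), this forces $t^*_{2e_i}=\frac12$ and $B_{ii}=o(\varepsilon)$ for every $i$. Now apply (8) to $v=2e_i$ and the two representatives tending to $\pm\frac12$. Since $g_{2e_i}(\pm\frac12)=0$, we get $\tau=o(\varepsilon)$.

Finally, $2h=\sum_ih_i(2e_i)$ and $\theta$ is a homomorphism. Hence $2t_h^*\equiv\frac12\sum_ih_i\pmod1$, that is,
$$t_h^*\equiv c_h\pm\tfrac14\pmod1$$
for one choice of sign. So $\theta(h)$ has a representative tending to $c_h\pm\frac14\in[-\frac34,\frac34]$. For this representative, (8) gives
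$$\langle h,Bh\rangle\ge\varepsilon\bigl(\tfrac18-\tfrac1{16}\bigr)-o(\varepsilon).$$
The average of the left side over $h\in\{\pm1\}^n$ is $\operatorname{tr}B$. Thus $\operatorname{tr}B\ge\varepsilon/16-o(\varepsilon)$, contradicting (10). ∎

## 6. Two consequences

**Corollary 11.** *The inequality $\vartheta_T<\vartheta_L$ for $d\ge3$, and the inequality $\delta_T>\delta_L$ for $d\ge4$, each hold on a nonempty open set of convex bodies in the Hausdorff metric. In particular, each holds for some centrally symmetric polytope and for some centrally symmetric, smooth, strictly convex body.*

*Proof.* If $K\subset K'\subset(1+\eta)K$, then each of the four densities of $K'$ is within a factor $(1+\eta)^d$ of the corresponding density of $K$. The densities are also invariant under scaling and translation, so they are continuous. Both named classes are dense among centrally symmetric convex bodies. ∎

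Cassels asked whether a Cartesian product can have a lattice packing denser than the product of the optimal lattice packings of its factors. Gargava [7] recently gave an example in dimension eight, the product of two four-dimensional balls. Our construction gives an example in dimension five in which one factor is a segment.

**Corollary 12.** *There are centrally symmetric convex bodies $K\subset\mathbb R^4$ and $K'\subset\mathbb R^3$ with*
$$\delta_L(K\times[0,1])>\delta_L(K),\qquad \vartheta_L(K'\times[0,1])<\vartheta_L(K').$$

*Proof.* Let $X=\Gamma\cup(\Gamma+z)$ be the packing set constructed for $K$. Consider the translates of $K\times[0,1]$ by the lattice $(\Gamma\times\{0\})+\mathbb Z(z,\frac12)$. Every generic horizontal section is a translate of $K+X$. So this is a lattice packing with the same density as $K+X$. The argument for coverings is identical. ∎

## References

1. A. Balitskiy, *Equality cases in Viterbo's conjecture and isoperimetric billiard inequalities*, Int. Math. Res. Not. (2020).
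2. R. P. Bambah and C. A. Rogers, *Covering the plane with convex sets*, J. London Math. Soc. 27 (1952), 304–314.
3. A. Bezdek and W. Kuperberg, *Dense packing of space with various convex solids*, arXiv:1008.2398.
4. P. Brass, W. Moser and J. Pach, *Research Problems in Discrete Geometry*, Springer, 2005.
5. H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, *The sphere packing problem in dimension 24*, Ann. of Math. 185 (2017), 1017–1033.
6. L. Fejes Tóth, *Some packing and covering theorems*, Acta Sci. Math. (Szeged) 12A (1950), 62–67.
7. N. P. Gargava, *On two counterexamples in the geometry of numbers*, arXiv:2607.11695.
8. T. C. Hales, *A proof of the Kepler conjecture*, Ann. of Math. 162 (2005), 1065–1185.
9. J. Januszewski, *Covering the plane with translates of a triangle*, Discrete Comput. Geom. 43 (2010), 167–178.
10. Y. Lian and F. Xue, *Minimal covering bodies and a Minkowski-type criterion for lattice coverings*, arXiv:2606.14584.
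11. P. McMullen, *Convex bodies which tile space by translation*, Mathematika 27 (1980), 113–121.
12. C. A. Rogers, *The closest packing of convex two-dimensional domains*, Acta Math. 86 (1951), 309–321.
13. K. Sriamorn and F. Xue, *On the covering densities of quarter-convex disks*, arXiv:1411.4409.
14. S. K. Stein, *A symmetric star body that tiles but not as a lattice*, Proc. Amer. Math. Soc. 36 (1972), 543–548.
15. M. Viazovska, *The sphere packing problem in dimension 8*, Ann. of Math. 185 (2017), 991–1015.
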